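\documentclass[aps,prl,onecolumn]{revtex4-2}
\usepackage{amsmath,amssymb,bm}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\bphi}{{\bm\phi}}
\newcommand{\grad}{{\bm\nabla}}
\newcommand{\eps}{\varepsilon}
\begin{document}
\title{Chaos without inertia in the two-dimensional viscoelastic Kolmogorov flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that the two-dimensional Kolmogorov flow of a sufficiently dilute
Oldroyd-B fluid has chaotic solutions at zero Reynolds number, and at all
sufficiently small positive ones. For open intervals of the Weissenberg number
and every large enough forcing wavenumber, there is a compact invariant set
with positive topological entropy and infinitely many periodic flows. The
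proof is analytical and uses no stress diffusion. It rests on a closed form of
the dispersion relation at small polymer concentration $\eta$, which also
gives the sharp instability threshold $Wi\simeq 8/\sqrt{3\eta}$.
\end{abstract}
\maketitle

A polymer solution can flow irregularly when inertia is negligible. This
state, called elastic turbulence, was discovered in curved geometries, where it
strongly enhances mixing \cite{GS00,GS01}. Berti {\it et al.} \cite{BBBCM08}
found it in simulations of a very simple system, the Oldroyd-B fluid driven by
a steady sinusoidal force in a periodic square. Later computations on this
Kolmogorov flow identified travelling waves \cite{BB10}, period doublings
\cite{NGT25} and a transition through bursts \cite{LK25}, the last two with
diffusion added to the polymer stress. Its elastic instability has now been
seen in the laboratory \cite{BCVPV26}. To our knowledge, however, all the
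evidence that these equations are chaotic is numerical. (For the Newtonian
flow, whose nonlinearity is inertial, see the recent preprint \cite{NS26}.)

In this letter we prove the existence of chaos for the equations, the forcing
and the square geometry of Ref.~\cite{BBBCM08}, down to exactly zero Reynolds
number. We take the solution dilute and the forcing scale small compared with
the box. In this regime the stability problem can be solved at all wavenumbers.
Its solution reveals three resonant long waves, whose interaction through the
polymer normal stress produces an irregular sequence of bursts and reversals.

We consider the Oldroyd-B model \cite{BCAH87} on a periodic square of side
$2\pi$, with a force proportional to $(\sin(y/L),0)$ and $L=1/N$, $N$ an
integer. As in \cite{BBBCM08}, $\nu$ is the solvent viscosity, $\eta\nu$ the
polymer viscosity, $2/\tau$ the relaxation rate of the conformation tensor
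${\bm\sigma}$, and $U_0$ the laminar velocity amplitude. The Reynolds and
Weissenberg numbers are $Re=U_0L/[\nu(1+\eta)]$ and $Wi=\tau U_0/L$. In units
of $L$ and $\tau/2$,
\begin{align}
\cR(\partial_t{\bm u}+{\bm u}\cdot\grad{\bm u})
&=-\grad p+\Delta{\bm u}+\eta\grad\cdot{\bm\sigma}+(1+\eta)W(\sin y,0),
\label{eq:u}\\
\partial_t{\bm\sigma}&=\cN({\bm u},{\bm\sigma})-{\bm\sigma}+{\bm 1},\qquad
\cN({\bm u},{\bm\sigma})=-{\bm u}\cdot\grad{\bm\sigma}
+(\grad{\bm u})^T{\bm\sigma}+{\bm\sigma}\,\grad{\bm u}.
\label{eq:sigma}
\end{align}
Here $W=Wi/2$, $\cR=(1+\eta)Re/W$, $(\grad{\bm u})_{ij}=\partial_iu_j$, and
${\bm u}$ is incompressible with zero mean. The laminar solution is
\begin{equation}
{\bm u}_0=(W\sin y,0),\qquad
{\bm\sigma}_0=\begin{pmatrix}1+2W^2\cos^2y&W\cos y\\ W\cos y&1\end{pmatrix}.
\end{equation}
The dilute limit $\eta\to0$ will be taken at fixed
\begin{equation}
g=\eta W^2/2=\eta\,Wi^2/8 ,
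\end{equation}
so that $h=1/W$ is small and $\eta=2gh^2$.

The elastic instability of this flow was found by Boffetta {\it et al.}
\cite{BCMPV05}, who combined numerics with a multiple-scale calculation of the
eddy viscosity. At $\eta=0.3$ the assumed scale separation fails in the elastic
range, and the weakly nonlinear theory of Ref.~\cite{B07} is confined to the
inertial instability. The elastic instability was later identified with the
travelling centre mode \cite{KP24} and followed numerically across
concentrations, for transverse periods of up to seven forcing wavelengths
\cite{LK25}. We prove the following two statements, of which the second is our
main result.

\medskip\noindent
(A) {\it Let $Re=0$, fix $g>0$ and take $\eta$ small enough. Among
perturbations of the laminar flow with arbitrary wave vector, every eigenvalue
$\lambda$ with $\Re\lambda\ge0$ is real and belongs to a Bloch wave vector of
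size $O(\eta^{1/2})$. There are no such eigenvalues if $g<8/3$, and there are
positive ones if $g>8/3$.}

\medskip\noindent
(B) {\it Fix any sufficiently large $g_*$. For each small enough $\eta>0$ there
are $N_0$, $Re_0>0$ and an open interval of Weissenberg numbers, on which
$g\to g_*$ as $\eta\to0$, with the following property. For all $Wi$ in this
interval, all $N\ge N_0$ and all $0\le Re\le Re_0$,
Eqs.~(\ref{eq:u},\ref{eq:sigma}) have an invariant set of classical solutions,
defined for $t\in\mathbb{R}$ and with ${\bm\sigma}$ positive definite, which is
compact in $L^2$, has positive topological entropy and contains infinitely
many periodic orbits. The solutions are coded at their successive returns to a
cross-section, by $0$ if a certain large-scale amplitude keeps its sign and by
$1$ if it reverses. Every bi-infinite sequence without two consecutive zeros
occurs.}
\medskip

We begin with the linear problem at $Re=0$. Let
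$\bphi={\bm\sigma}-{\bm\sigma}_0$, and let $\cS\bphi$ be the Stokes flow driven
by $\eta\grad\cdot\bphi$. The linearized operator is
$\cL\bphi=\cN({\bm u}_0,\bphi)-\bphi+\cN(\cS\bphi,{\bm\sigma}_0)$. Write
\[
(\phi_{xx},\phi_{xy},\phi_{yy})=(W^2a,Wb,d)\,e^{ikx},\qquad
\cS\bphi=W(\psi',-ik\psi)\,e^{ikx},
\]
where $a,b,d,\psi$ are $e^{iqy}$ times $2\pi$-periodic functions of $y$, and
$|q|\le1/2$. We put
\[
(k,q)=h(K,Q),\quad \rho^2=K^2+Q^2,\quad c=K^2/\rho^2,\quad
z=1+\lambda,\quad s(y)=z+iK\sin y .
\]
The equation $\cL\bphi=\lambda\bphi$ becomes
\begin{equation}
\begin{aligned}
s\,d&=2K^2\psi\cos y-2iK\psi',\\
s\,b&=\psi''+(k^2+s''-2s'^2)\psi+d\cos y,\\
s\,a&=2iK(h^2+2\cos^2y)\psi'+2(2s''\psi+\psi''+b)\cos y,
\end{aligned}
\label{eq:abd}
\end{equation}
together with the curl of the momentum balance,
\begin{equation}
\Delta^2\psi+\eta\,(n'+b''+k^2b)=0,\qquad n=iK(a-h^2d),\qquad
\Delta=\partial_y^2-k^2 .
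\label{eq:psi}
\end{equation}
For $k=q=0$ the operator $\cL$ is bounded and triangular, with spectrum
$\{-1,-1-\eta\}$. From now on $\rho>0$, $h\le1$, $\Re z\ge1/2$, and $g$ lies in
a fixed compact subset of $(0,\infty)$. We denote by $\langle\cdot\rangle$ the
average over $y$, taken after removing any Bloch factor, and by $\|\cdot\|$ the
root mean square norm.

We first show that waves with large $\rho$ are damped. Eliminating $a$ and $d$
gives
\begin{align*}
b&=\frac{\psi''+k^2\psi}{s}-\frac{2s'}{s^2}\psi'
+\Big(\frac{s''}{s}-\frac{2s'^2}{s}-\frac{2s'^2}{s^2}\Big)\psi,\\
n&=\omega\psi+4\Big(\frac{s'^2-k^2}{s}-\frac{s'^2}{s^3}\Big)\psi'
+\frac{2s'}{s}\Big(\psi''-k^2\psi+\frac{\psi''+k^2\psi}{s}\Big),\\
\omega&=\Big(\frac{4s'^2}{s}+\frac{2s'^2}{s^2}\Big)'
-\Big(\frac4s+\frac2{s^2}\Big)s's'' .
\end{align*}
Let $\rho\ge1$. We have $|s|\ge1/2$ and $|s'|,|s''|\le\rho$. Changing variable
from $y$ to $\Im s$ on each half period gives
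\[
\|s'/s\|^2\le\frac{|K|}{\pi}\int_{-\infty}^\infty\frac{dt}{1/4+t^2}\le2\rho .
\]
The last term of $\omega$ is odd about $y=\pi/2$, so it has zero mean. Hence
$\omega=\Omega'$ with $\Omega$ periodic and $\|\Omega\|\le C\rho^{3/2}$. Put
$\kappa=h\rho$ and $\Gamma=\kappa^{-2}+\kappa^{-3/2}$. If $\|\Delta\psi\|=1$,
the Fourier series of $\psi$ and the Cauchy-Schwarz inequality give
\[
\|\psi\|_\infty\le C\Gamma,\quad \|\psi'\|_\infty\le C\kappa\Gamma,\quad
\|\psi'\|\le1/\kappa,\quad \|\psi''\|+k^2\|\psi\|\le2 .
\]
Since $\kappa\le\rho$ and $\rho^{3/2}\Gamma\ge1$, we get
$\|b\|\le C\rho^{3/2}\Gamma$. Take a test function $\chi$ with the same Bloch
factor and $\|\Delta\chi\|=1$. The three terms of $\langle n\bar\chi'\rangle$
obey the same bound. For the first we use
$\langle\omega\psi\bar\chi'\rangle
=-\langle\Omega(\psi'\bar\chi'+\psi\bar\chi'')\rangle$,
for the second $\|\psi'\|_\infty\|\chi'\|\le C\Gamma$ and
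$k^2\|\psi'\|\|\chi'\|\le1$, and for the third
$\|s'/s\|\|\chi'\|_\infty\le C\rho^{1/2}\kappa\Gamma$. Thus
\begin{equation}
\eta\,|\langle(n'+b''+k^2b)\bar\chi\rangle|\le C\eta\rho^{3/2}\Gamma
=2Cg\,(\rho^{-1/2}+h^{1/2}).
\label{eq:short}
\end{equation}
This is less than $1/2$ when $h$ is small and $\rho\ge\rho_0$, with $\rho_0$
independent of $h$. Equation (\ref{eq:psi}) is then coercive. A source $F$ in
$(\lambda-\cL)\bphi=F$ adds $O(\|F\|)$ to $a,b,d$ and to the weak form of
(\ref{eq:psi}). So, for each small $h$, the resolvent is bounded uniformly in
$\rho\ge\rho_0$ and $\Re\lambda\ge-1/2$.

For $\rho\le\rho_0$ only one Fourier mode of the velocity is strongly coupled
to the stress. By (\ref{eq:psi}), the coefficient of $e^{iqy}$ in $\psi$ is
\begin{equation}
\ell(a,b,d)=\frac{2g}{\rho^4}\Big[\frac{KQ}{h}\langle a-h^2d\rangle
+(Q^2-K^2)\langle b\rangle\Big].
\label{eq:ell}
\end{equation}
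The rest of $\psi$ is $O(h^2)$ and is two derivatives smoother than $(a,b,d)$.
Therefore $\cL=\cL^\flat+\Phi\,\ell$, where $\Phi$ collects the $\psi$ terms of
(\ref{eq:abd}) at $\psi=e^{iqy}$. Up to $O(h^2)$ in any fixed Sobolev space,
$\cL^\flat$ is multiplication by a triangular matrix with diagonal
$-1-iK\sin y$. A Neumann series shows that $G=(\lambda-\cL^\flat)^{-1}$ is
analytic in $(\lambda,K,q,h,g)$, with bounds uniform in $\Re\lambda\ge-1/2$.
With $e=G\Phi$ we obtain
\begin{equation}
(\lambda-\cL)^{-1}F=GF+\frac{\ell(GF)}{D}\,e,\qquad D=1-\ell(e).
\label{eq:res}
\end{equation}
The eigenvalues are the zeros of $D$. All these operators have real matrices in
the Fourier basis when $\lambda$ is real, so $D$ is then real.

The factor $1/h$ in (\ref{eq:ell}) is compensated by symmetry. Let $\alpha$ and
$\beta$ be the values of $\langle a-h^2d\rangle$ and $\langle b\rangle$ on $e$.
The substitutions $(y,q)\to(\pi-y,-q)$ and $(y,K)\to(y+\pi,-K)$, each combined
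with $(a,d)\to(-a,-d)$, preserve (\ref{eq:abd},\ref{eq:psi}). Hence $\alpha$ is
odd, and $\beta$ is even, in each of $K$ and $q$. Also $\Phi=0$ at $K=q=0$. It
follows that $\alpha=Kq\alpha_1$ and $\beta=K^2\beta_1+q^2\beta_2$ with analytic
coefficients, and
\[
D=1-2g\big[c(1-c)\alpha_1+(1-2c)\big(c\beta_1+h^2(1-c)\beta_2\big)\big].
\]
At $h=q=0$, Eqs.~(\ref{eq:abd}) and
$\langle s''/s\rangle=\langle s'^2/s^2\rangle$ give $\alpha_1=2(I_3-I_1)$ and
$\beta_1=I_1+I_2/2$, where $I_j=\langle2s^{-j}\cos^2y\rangle$. The integral
$I_1$ is elementary and the others follow by differentiation in $z$:
\[
I_1=\frac2{z+R},\quad I_2=\frac2{R(z+R)},\quad I_3=\frac1{R^3},\qquad
R=\sqrt{z^2+K^2},\quad \Re R>0 .
\]
Since $q=hQ$, we conclude that $D=D_0+O(h)$, uniformly in $0<\rho\le\rho_0$ and
$\Re z\ge1/2$, with
\begin{equation}
D_0=1+gc\left[\frac4{z+R}-\frac{2(1-2c)}{R(z+R)}-\frac{4(1-c)}{R^3}\right].
\label{eq:D0}
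\end{equation}
Away from $\rho=0$ the derivatives in $(z,g,K,Q)$ converge too.

This dispersion relation admits no oscillatory instability. We claim that {\it in
$\Re z\ge1$ the function $D_0$ has no zero if $D_0(z=1)>0$, and otherwise has
exactly one, which is real and satisfies $\partial_zD_0>0$.} The case $c=0$ is
trivial. For $c>0$ consider
\begin{equation}
E=\frac{z+R}{2gc}D_0=\frac{z+R}{2gc}+2-\frac{1-2c}{R}
-2(1-c)\Big(\frac1{R^2}+\frac z{R^3}\Big).
\label{eq:E}
\end{equation}
Note that $|R|^2=|z+iK||z-iK|\ge|z|\ge1$. If $c\ge1/2$, this gives $\Re E>0$.
If $c<1/2$ and $K^2\ge2$, then
\[
|R|^4\ge(|z|^2-K^2)^2+4K^2\ge\max\{8,\;2|z|^2+3\}.
\]
The inequality of means gives $(2|z|^2+3)^3\ge81|z|^4$, so $|z/R^3|\le1/3$ and
$\Re E>2-8^{-1/4}-2^{-1/2}-2/3>0$. There remains the case $c<1/2$, $K^2\le2$.
Suppose that $\vartheta=\arg z>0$. Then
\[
R^2/(\Re z)^2=1+(K/\Re z)^2-\tan^2\vartheta+2i\tan\vartheta
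\]
has real part less than $3$, so
$2\vartheta\ge\arg R^2\ge\arctan(\frac23\tan\vartheta)\ge2\vartheta/3$. Thus
$1/R$, $1/R^2$ and $z/R^3$ lie in the closed lower half plane, and $\Im E>0$.
By conjugation all zeros are real. On the half line $z\ge1$ we have
$\partial_z(z/R^3)=(K^2-2z^2)/R^5\le0$, so $\partial_zE>0$, and $E\to\infty$.
The claim follows.

For $0<c<1/2$, the value $E(z=1)$ increases strictly with $|K|$, starting from
$1/(gc)-3+6c$ at $K=0$. The maximum of $c(3-6c)$ is $3/8$, attained at $c=1/4$.
If $g<8/3$, $|D_0|$ is therefore bounded below on $\Re z\ge1$, $|K|\le\rho_0$,
$0\le c\le1$, and $D$ has no zeros there for small $h$. If $g>8/3$, then $D_0$
has a simple zero $z>1$ for $c=1/4$ and small $K\neq0$, and so does $D$. For any
$g$, conjugate pairs of nonreal zeros of $D$ in $\Re z\ge1$ cannot persist as
$h\to0$, since they would accumulate at a nonreal or multiple zero of $D_0$.
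Together with (\ref{eq:short}), this proves (A). The condition $D_0=0$ at $z=1$,
$K\to0$ is the vanishing of the eddy viscosity, the criterion used in
\cite{BCMPV05}. Statement (A) shows that in the dilute limit no other mode
precedes it.

We now look for three neutral waves in resonance. Put $\delta=g^{-1/2}$ and
$\theta=\delta Q/K$. At $z=1$, Eq.~(\ref{eq:D0}) reads
\begin{equation}
D_0=1+\frac{\delta^2B-A\theta^2}{(\delta^2+\theta^2)^2},\qquad
A(K)=\frac2R+\frac4{R^3}-\frac6{1+R},\qquad B(K)=\frac2R+\frac2{1+R}.
\label{eq:AB}
\end{equation}
The sign of $A$ is that of $2+2R+R^2-2R^3$, which is negative for $R\ge5/3$. So
all waves with $|K|\ge4/3$ are stable. For $0<K\le1$ we have
\begin{equation}
\frac{5}{2\sqrt2}K\le-A'(K)
=\frac KR\Big(\frac2{R^2}+\frac{12}{R^4}-\frac6{(1+R)^2}\Big)\le14K ,
\label{eq:Ap}
\end{equation}
and $A\ge A(1)=6-4\sqrt2>0$. For these $K$ and small $\delta$, $D_0\le0$ exactly
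when $\theta_-\le|\theta|\le\theta_+$. The neutral values are simple roots for
$\delta>0$, and they are analytic in $(K,\delta)$ up to $\delta=0$:
\[
\theta_+=\sqrt A+O(\delta^2),\qquad
\theta_-=\delta\sqrt{B+\delta^2}/\theta_+ .
\]
Choose
\begin{equation}
(K_1,Q_1)=K(1,\theta_+/\delta),\qquad (K_2,Q_2)=K(1,-\theta_-/\delta),\qquad
(K_3,Q_3)=-(K_1,Q_1)-(K_2,Q_2).
\label{eq:triad}
\end{equation}
The first two waves are neutral, and the third is neutral if
\begin{equation}
\Psi(K,\delta)=\theta_+(K)-\theta_-(K)-2\theta_+(2K)=0 .
\label{eq:Psi}
\end{equation}
At $\delta=0$ this means $A(K)-4A(2K)=0$. The left side is about $-0.38$ at
$K=4/9$ and $0.45$ at $K=1/2$, so it has a root between them. By (\ref{eq:Ap}),
\[
A'(K)-8A'(2K)>A'(K)-4A'(2K)\ge(10\sqrt2-14)K>0\qquad(0<K\le1/2).
\]
At the root, $\partial_K\Psi=[A'(K)-8A'(2K)]/(2\sqrt A)>0$ and
$\partial_\delta\Psi=-\sqrt{B/A}<0$. Thus for every large $g$ there is a neutral
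triad, with $4/9<K<1/2$ and $dK/d\delta>0$.

Along this curve of triads, the quantity $\Theta=(Q_1-Q_2)/\sqrt g$ equals
$2K[\theta_+(K)-\theta_+(2K)]$. At $\delta=0$,
\[
d\Theta/dK=\sqrt A+K[A'(K)-4A'(2K)]/\sqrt A>0 .
\]
Now regard $g$, $K=K_1=K_2$, $Q_1$ and $Q_2$ as free, and let $\lambda_j$ be the
three roots of $D_0$ near $\lambda=0$. Their differentials are independent,
because $\theta_\pm$ are simple and $\partial_K\Psi\ne0$. Since $\Theta$ has a
nonzero derivative along their common zero set,
\begin{equation}
(g,K,Q_1,Q_2)\mapsto(\lambda_1,\lambda_2,\lambda_3,\Theta)
\label{eq:diffeo}
\end{equation}
is a local diffeomorphism at each neutral triad with large $g$.

Apart from the six points $\pm(K_j,Q_j)$, the whole lattice generated by a
neutral triad is stable. Indeed, it consists of columns at the multiples of $K$,
and by symmetry we need only consider nonnegative multiples. In column $0$ we
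have $D_0=1$. Columns $3K,4K,\dots$ lie beyond $4/3$. In column $K$ the values
of $\theta$ are spaced by $\theta_++\theta_-$, so all but the two chosen ones
have $|\theta|>\theta_+$. In column $2K$ they are spaced by
$(\theta_++\theta_-)/2$, starting from $(\theta_+-\theta_-)/2=\theta_+(2K)$. The
only other value with $|\theta|\le\theta_+(2K)$ is $-\theta_-(K)$. This is the
point $2(K_2,Q_2)$, which is stable because $E(z=1)$ increases along a ray.

To fit the triad into a periodic domain, the forcing wave vector must belong to
its lattice. Let $\Theta_*$ be the value of $\Theta$ at the neutral triad with
$g=g_*$. For small $\eta$, let $m$ be the integer part of
$\sqrt{2/\eta}/\Theta_*$, and set
\[
{\bm k}_1=(0,1)-m{\bm k}_0,\qquad {\bm k}_2=(0,1)-(m+1){\bm k}_0,\qquad
{\bm k}_3=-{\bm k}_1-{\bm k}_2 .
\]
These generate the lattice $\Lambda=\mathbb{Z}(0,1)+\mathbb{Z}{\bm k}_0$. The
three parameters $(W,{\bm k}_0)$ are equivalent to $(g,K_1,Q_1)$, and
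\[
K_2=(1+1/m)K_1,\qquad Q_2=(1+1/m)Q_1-\sqrt g\,\sqrt{2/\eta}\,/m .
\]
As $\eta\to0$ these relations become $K_2=K_1$ and $\Theta=\Theta_*$. The three
exact eigenvalues, as functions of $(g,K_1,Q_1)$, therefore converge in $C^1$ to
a map which by (\ref{eq:diffeo}) has a nondegenerate zero. So for each small
$\eta$ there is a critical value of $(W,{\bm k}_0)$ at which all three vanish,
and near which they are local coordinates. Only a bounded number of points of
$\Lambda$ have $\rho\le\rho_0$, and they converge to the lattice just examined.
Hence the rest of the spectrum on $\Lambda$ lies in
$\Re\lambda<-\delta_0<0$, uniformly near the critical value.

We next determine how the three waves interact. We restrict
(\ref{eq:u},\ref{eq:sigma}) to the invariant class of real fields with Fourier
support in $\Lambda$, with ${\bm u}$ odd and ${\bm\sigma}$ even under
${\bm x}\to-{\bm x}$. Each pair $\pm{\bm k}_j$ contributes one real eigenfield
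$\bphi_j$, the sum of the Bloch wave $e$ and its conjugate. Let $\Pi$ be the
spectral projection on these fields. By (\ref{eq:res}) it acts on each of the six
Bloch classes as $F\mapsto e\,\ell(GF)/\partial_zD$, so it is bounded from $L^2$
to $H^4$. The only resonance among the six wave vectors is
${\bm k}_1+{\bm k}_2+{\bm k}_3=0$. For $\bphi=\sum\zeta_j\bphi_j$ we thus have
\[
\Pi\cN(\cS\bphi,\bphi)=\gamma_1\zeta_2\zeta_3\bphi_1
+\gamma_2\zeta_1\zeta_3\bphi_2+\gamma_3\zeta_1\zeta_2\bphi_3 ,
\]
with real coefficients $\gamma_j$.

To find their limit, use the coordinate $\tilde x=hx$. The tensor components in
the coordinates $(\tilde x,y)$ are precisely $(a,b,d)$, and $\cN$ keeps its form.
As $h\to0$, the velocity of the $j$th Bloch wave tends to
$(0,-iK_je^{iK_j\tilde x})$. At $\lambda=0$, $e$ and $G\cN$ then become the first
and second order terms in $v$ of the solution of
\begin{equation}
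\cN\big((\sin y,v(\tilde x)),\tilde{\bm\sigma}\big)
=\tilde{\bm\sigma}-{\rm diag}(0,1).
\label{eq:passive}
\end{equation}
For $v=v'e^{iK'\tilde x}+v''e^{iK''\tilde x}$, let $M(K',K'')$ be the coefficient
of $v'v''e^{i(K'+K'')\tilde x}$ in $\langle\tilde\sigma_{11}\rangle$. It is real
analytic on $\mathbb{R}^2$, since the only denominators in the expansion have the
form $1+iK\sin y$ with $K$ real. For constant $v$, Eq.~(\ref{eq:passive}) gives
\[
\tilde\sigma_{22}=1,\qquad \tilde\sigma_{12}=\frac{\cos y+v\sin y}{1+v^2},\qquad
\langle\tilde\sigma_{11}\rangle=2\langle\tilde\sigma_{12}\cos y\rangle
=\frac1{1+v^2}.
\]
Hence $M(0,0)=-2$, and $M(-K,2K)M(-K,-K)$ has only finitely many zeros in
$[4/9,1/2]$. As $K$ is strictly monotone in $g$, they are avoided for all large
$g_*$. By (\ref{eq:ell}), with $\{j,l,l'\}=\{1,2,3\}$,
\begin{equation}
h\gamma_j\to-\frac{2g_*K_1K_2K_3\,Q_j}{\rho_j^4\,\partial_zD_0(K_j,Q_j)}\,
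M(-K_l,-K_{l'})\ne0 .
\label{eq:gamma}
\end{equation}
The factor $M$ is the same for $j=1$ and $j=2$, while $Q_1Q_2<0$ and
$\partial_zD_0>0$. Therefore $\gamma_1\gamma_2<0$.

We now fix $\eta$. Multiplying $\bphi_j$ by $\pm|\gamma_l\gamma_{l'}|^{-1/2}$ and
relabelling, we may assume $\gamma=(-1,1,1)$. Given $\mu>0$, for small $\eps>0$
the condition
\begin{equation}
|(\lambda_1,\lambda_2,\lambda_3)-\eps(\mu,-1,-1-\mu)|<\eps^2
\label{eq:window}
\end{equation}
defines a nonempty open set of $(W,{\bm k}_0)$ near the critical value. We shall
show that amplitudes $\eps\zeta=\eps(X,Y,Z)$ then obey, in the slow time $\eps t$
and up to an error $O(\eps)$,
\begin{equation}
\dot X=\mu X-YZ,\qquad \dot Y=-Y+XZ,\qquad \dot Z=-(1+\mu)Z+XY .
\label{eq:ode}
\end{equation}
Chaos in triads with one growing and two damped waves has long been known
numerically \cite{VR76,WFO80}, also for real systems of this form \cite{CL04}.
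The idea of reducing such a system to a one-dimensional map, by separating slow
and fast phases, is taken from Hughes and Proctor \cite{HP90}. We need a rigorous
version of it for (\ref{eq:ode}) as $\mu\to0$.

The system is invariant under $(X,Z)\to(-X,-Z)$. In terms of $w=Z/Y$,
\[
\dot X=\mu X-Y^2w,\qquad \dot Y=Y(Xw-1),\qquad \dot w=X(1-w^2)-\mu w .
\]
Orbits starting with $Y>0$, $|w|\le1$ have $Y>0$, $|w|<1$ at all later times. Let
$V(\xi)=\xi-1-\ln\xi$, and consider the section
\begin{equation}
|X|=1,\qquad Y=e^{-V(\xi)/\mu}\quad(\xi>1),\qquad |w|\le1 .
\label{eq:section}
\end{equation}
Let $\Sigma$ be its compact part on which $\xi$ lies in $J_0=[1.5,1.9]$ or
$J_1=[2.1,2.9]$. The estimates below are uniform for orbits starting on $\Sigma$.

Call the motion slow when $Y\le Y_*=\mu^{2/3}$ and $1/20\le|X|\le4$. In a slow
phase $\dot X=\mu X[1+O(\mu^{1/3})]$, so the phase lasts a time $O(1/\mu)$. Take
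$X>0$. Then $\dot w\ge(1/20-\mu)(1+w)+\mu$ for $w\le0$, and
$\dot w\ge(1-w)/20-\mu$ for $w\ge0$. Hence $w=1-O(\mu)$ after a time
$O(|\ln\mu|)$. For either sign of $X$,
\begin{equation}
\frac{d}{dt}\big[\mu\ln Y-V(|X|)\big]=\mu(Xw-|X|)+O(\mu^{4/3}),
\label{eq:slow}
\end{equation}
so the bracket changes by $o(1)$ during the whole phase. An orbit leaving
$\Sigma$ with $X=1$ therefore reaches $Y=Y_*$ at $X=\xi+o(1)$, with $Y-Z=O(\mu)$.

A burst follows. Put $(X-1,Y)=\varrho(\cos\varphi,\sin\varphi)$. Then
\[
\frac d{dt}(Y-Z)=-(1+X)(Y-Z)+\mu Z,\qquad
\varrho\dot\varrho=\mu X(X-1)-Y(Y-Z).
\]
As long as $\varrho\le1.95$ we have $1+X\ge0.05$, so $Y-Z$ remains $O(\mu)$.
Consequently $\varrho=\xi-1+o(1)<1.95$ for a time $\mu^{-1/2}$ at least. During
this time $\dot Y=(X-1)Y+O(\mu)$ and $\dot\varphi=\varrho\sin\varphi+O(\mu)$.
While $Y\ge Y_*$ the latter gives $\dot\varphi\ge\frac12\varrho\sin\varphi$, so
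$Y$ returns to $Y_*$ within a time $O(|\ln\mu|)$. The former shows that it does
so on the far side of the circle, at $X=2-\xi+o(1)$.

Now $0.1-o(1)\le|X|\le0.9+o(1)$, and a second slow phase begins. In it $Y$
decreases and $|X|$ grows, until the orbit crosses (\ref{eq:section})
transversally. The only other passage through $|X|=1$ occurs in the burst, at
$Y=\xi-1+o(1)$, so the return time $T$ is continuous on $\Sigma$. By
(\ref{eq:slow}), the new coordinate $\xi'$ satisfies
\begin{equation}
V(\xi')=V(|2-\xi|)+o(1).
\label{eq:map}
\end{equation}
The sign of $X$ is kept for $\xi\in J_0$ and reversed for $\xi\in J_1$. The
values of $V$ at $0.9$, $1.5$, $0.5$, $2.1$, $2.9$, $0.1$ increase in this order
(they are about $0.005$, $0.095$, $0.19$, $0.36$, $0.84$, $1.40$). We can
therefore fix $\mu$ so small that, for all $|w|\le1$,
\begin{equation}
\xi'<2.1\ \ \text{at }\xi=1.5,\qquad
\xi'>2.9\ \ \text{at }\xi=1.9\text{ and }2.1,\qquad
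\xi'<1.5\ \ \text{at }\xi=2.9 .
\label{eq:cover}
\end{equation}
Thus $J_0$ is stretched across $J_1$, and $J_1$ across both intervals.

It remains to control all the other modes of (\ref{eq:u},\ref{eq:sigma}). Let
$\|\cdot\|_j$ be the $H^j$ norm on the periodic cell dual to $\Lambda$. The
constants below are uniform for $(W,{\bm k}_0)$ near the critical value. By
(\ref{eq:short}) and (\ref{eq:res}), the resolvent of $\cL$ is bounded in $L^2$
on $\Re\lambda\ge-\delta_0$, outside a small disc around the $\lambda_j$. Now
$\partial_x$ commutes with $\cL$, and $[\partial_y,\cL]$ is $-W\cos y\,\partial_x$
plus an operator bounded on every $H^j$. Induction on the number of $y$
derivatives gives the same resolvent bound in $H^3$. On $\ker\Pi$ it extends into
the disc by the maximum principle. We use the quantitative Gearhart-Pr\"uss
theorem \cite{HS10}: a strongly continuous semigroup on a Hilbert space, with norm
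at most $C_1e^{C_1t}$ and resolvent at most $C_2$ on $\Re\lambda\ge-\delta_0$, has
norm at most $C(C_1,C_2,\delta_0)e^{-\delta_0t}$. It provides a time $t_0$ at
which $e^{t_0\cL}$ has $H^3$ norm at most $1/2$ on $\ker\Pi$. Following Datko
\cite{D70}, define
\[
\cQ(F,F')=\int_0^{t_0}(e^{t\cL}F,e^{t\cL}F')_{H^3}\,dt .
\]
Since $e^{t\cL}$ is a group, $\cQ(F)=\cQ(F,F)$ is equivalent to $\|F\|_3^2$.

Without stress diffusion, advection loses a derivative. This loss cancels in
$\cQ$: for incompressible ${\bm v}$,
\begin{equation}
|\cQ(F,{\bm v}\cdot\grad F)|\le C\|{\bm v}\|_4\|F\|_3^2 .
\label{eq:comm}
\end{equation}
To see this, write $\cL=-{\bm u}_0\cdot\grad+\cB$. The operator $\cB$ is a finite
sum of smooth functions times Fourier multipliers $\mathsf m$ that are homogeneous
of degree $0$ or $-1$. On $\Lambda$ these satisfy
$|\mathsf m({\bm k})-\mathsf m({\bm k}')|\,|{\bm k}'|\le C|{\bm k}-{\bm k}'|$.
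As $H^3$ is an algebra, it follows that
$\|[\cB,{\bm v}\cdot\grad]F\|_3\le C\|{\bm v}\|_4\|F\|_3$. Let ${\bm v}_t$ be the
push-forward of ${\bm v}$ by the laminar flow. It is incompressible,
$\|{\bm v}_t\|_4\le C\|{\bm v}\|_4$ for $t\le t_0$, and ${\bm v}_t\cdot\grad$
commutes with $\partial_t+{\bm u}_0\cdot\grad$. The difference
$H=e^{t\cL}({\bm v}\cdot\grad F)-{\bm v}_t\cdot\grad e^{t\cL}F$ therefore solves
\[
\partial_tH=\cL H+[\cB,{\bm v}_t\cdot\grad]e^{t\cL}F,\qquad H(0)=0,
\]
so $\|H\|_3\le C\|{\bm v}\|_4\|F\|_3$. The usual integration by parts gives
$|(F',{\bm v}_t\cdot\grad F')_{H^3}|\le C\|{\bm v}_t\|_4\|F'\|_3^2$. Taking
$F'=e^{t\cL}F$ proves (\ref{eq:comm}).

We decompose a solution as
\[
\bphi=\eps\sum_j\zeta_j\bphi_j+\bphi^\perp,\quad \Pi\bphi^\perp=0,\qquad
{\bm u}={\bm u}_0+{\bm v},\quad {\bm v}=\cS\bphi+{\bm r},
\]
where ${\bm r}=0$ if $Re=0$. With $\mathbb{P}$ the projection on incompressible
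fields, the exact equations are
\begin{equation}
\partial_t\bphi=\cL\bphi+\cN({\bm v},\bphi)+\cN({\bm r},{\bm\sigma}_0),\qquad
\cR\,\partial_t{\bm r}=\Delta{\bm r}
-\cR\,\mathbb{P}(\cS\partial_t\bphi+{\bm u}\cdot\grad{\bm u}).
\label{eq:exact}
\end{equation}
Fix an open ball containing all orbits of (\ref{eq:ode}) from $\Sigma$ up to time
$\max T+1$. Let $\cC$ be the set of $(\bphi^\perp,{\bm r})$ with
\[
\cQ(\bphi^\perp)\le C_0^2\eps^4,\qquad \|{\bm r}\|_4\le\eps^3 .
\]
It is convex, and compact in $L^2$. Suppose that $\zeta$ is in the ball,
$(\bphi^\perp,{\bm r})\in\cC$ and $C_0\eps\le1$. Then $\|{\bm v}\|_4\le C\eps$,
and since $\Pi$ is smoothing,
\[
\|\partial_t\bphi^\perp-\cL\bphi^\perp+{\bm v}\cdot\grad\bphi^\perp\|_3
\le C\eps^2 ,
\]
with $C$ independent of $C_0$. Moreover $\|\partial_t\bphi\|_2\le C$, so
$\|\cS\partial_t\bphi+{\bm u}\cdot\grad{\bm u}\|_3\le C$. Using
$2\cQ(F,\cL F)=\|e^{t_0\cL}F\|_3^2-\|F\|_3^2$ and (\ref{eq:comm}), we obtain
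\begin{equation}
\begin{aligned}
\frac d{dt}\cQ(\bphi^\perp)&\le-\Big(\frac34-C\eps\Big)\|\bphi^\perp\|_3^2
+C\eps^2\|\bphi^\perp\|_3,\\
\frac\cR2\frac d{dt}\|{\bm r}\|_4^2&\le-\|\grad{\bm r}\|_4^2
+C\cR\|\grad{\bm r}\|_4 .
\end{aligned}
\label{eq:trap}
\end{equation}
Choose $C_0$ large, then $\eps$ small, then $Re_0$ so that $\cR\ll\eps^3$. By the
Poincar\'e inequality, each right side is negative when the corresponding
constraint is saturated. Hence a solution cannot leave $\cC$ while $\zeta$ stays
in the ball. The local theory is standard (see \cite{GS90,KMT08}). Energy
estimates for (\ref{eq:exact}) in $H^3\times H^4$ give existence as long as these
norms are bounded, and the $L^2$ estimate for a difference gives uniqueness and
$L^2$-continuous dependence on bounded sets. Accordingly, (\ref{eq:trap}) is
applied to smooth data, and the trapping property passes to the limit. For small
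$\eps$, ${\bm\sigma}={\bm\sigma}_0+O(\eps)$ is positive definite.

Applying $\Pi$ to (\ref{eq:exact}) and using (\ref{eq:window}), we find that
$\zeta$ obeys (\ref{eq:ode}) with an error $O(\eps)$. Since $\mu$ is fixed,
Gronwall's inequality shows that, for data in $\Sigma\times\cC$, $\zeta$ and
$\dot\zeta$ stay within $O(\eps)$ of the orbit of (\ref{eq:ode}) up to slow time
$T+1$. For small $\eps$ there is thus a unique crossing of $|X|=1$ near slow time
$T$. It defines a continuous return map of the full equations on
$\Sigma\times\cC$. The image has $|w'|<1$, its remainder lies in $\cC$, and the
sign rule and the strict inequalities (\ref{eq:cover}) still hold.

We conclude by the method of covering relations \cite{ZG04}. Let $(i_j)$ be a
periodic binary sequence without consecutive zeros. Doubling the period if
necessary, the corresponding signs of $X$ are periodic too. Write
$\Upsilon=(w,\bphi^\perp,{\bm r})$. On the product, over one period, of the
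compact convex sets $J_{i_j}\times[-1,1]\times\cC$, consider the continuous map
\[
\xi_j\mapsto\pi_j\big[\xi_j-(-1)^{i_j}(\xi_j'-\xi_{j+1})\big],\qquad
\Upsilon_j\mapsto\Upsilon_{j-1}' .
\]
Here a prime denotes the image under the return map, and $\pi_j$ is the nearest
point projection on $J_{i_j}$. Schauder's theorem gives a fixed point. By
(\ref{eq:cover}), an endpoint of $J_{i_j}$ is moved towards the opposite endpoint,
so each $\xi_j$ is interior at the fixed point. Hence $\xi_j'=\xi_{j+1}$, and we
have a periodic solution with the prescribed code. Every bi-infinite sequence
without consecutive zeros is a limit of periodic ones, so by compactness it too is
realized.

The points lying on bi-infinite orbits in $\Sigma\times\cC$ form a compact set. On
it the return map has the shift on these sequences as a continuous factor, and so
has entropy at least $\ln[(1+\sqrt5)/2]$. The section is transversal, and the
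return times lie between two positive constants. The solutions through this set
therefore form a compact invariant set of positive entropy. Finally, the open set
(\ref{eq:window}) contains the product of an interval of $W$ and a disc of vectors
${\bm k}_0$. For every large $N$ the disc contains a point of
$N^{-1}\mathbb{Z}^2$. With this choice $\Lambda\subset N^{-1}\mathbb{Z}^2$, so all
our solutions are periodic on the original square. This proves (B).

In conclusion, the Oldroyd-B equations with a steady sinusoidal force produce chaos
in two dimensions without inertia, walls or stress diffusion. In a dilute solution
the laminar flow first loses stability at $Wi\simeq8/\sqrt{3\eta}$, to stationary
oblique long waves. Well above this threshold, three such waves exchange energy
through the change that their transverse velocity induces in the polymer normal
stress. The theorem does not cover everything reported in Ref.~\cite{BBBCM08}. We
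have not quantified how small $\eta$ and how large $N$ must be, so we make no claim
for the simulated values $\eta=0.3$, $N=4$. The chaotic set has small amplitude and
is not shown to be attracting. The drag law, the energy spectrum and the Lagrangian
Lyapunov exponent of developed elastic turbulence are not derived here.

\begin{thebibliography}{99}

\bibitem{GS00}
A. Groisman and V. Steinberg, Nature {\bf 405}, 53 (2000).

\bibitem{GS01}
A. Groisman and V. Steinberg, Nature {\bf 410}, 905 (2001).

\bibitem{BBBCM08}
S. Berti, A. Bistagnino, G. Boffetta, A. Celani and S. Musacchio,
Phys. Rev. E {\bf 77}, 055306(R) (2008); arXiv:0712.3078.

\bibitem{BB10}
S. Berti and G. Boffetta, Phys. Rev. E {\bf 82}, 036314 (2010).

\bibitem{NGT25}
J. Nichols, R.D. Guy and B. Thomases, {\it A period-doubling route to chaos in
viscoelastic Kolmogorov flow}, arXiv:2407.16517.

\bibitem{LK25}
T. Lewy and R.R. Kerswell, {\it Revisiting 2D viscoelastic Kolmogorov flow:
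a centre-mode-driven transition}, arXiv:2410.07402.

\bibitem{BCVPV26}
C. Brouzet, M. Chopra, D. Vincenzi, J.R. Picardo and A. Varshney,
{\it Experimental evidence of elastic instability in viscoelastic Kolmogorov
flow}, arXiv:2611.21087.

\bibitem{NS26}
{\it The Navier-Stokes equations are chaotic}, arXiv:2612.09214.

\bibitem{BCAH87}
R.B. Bird, C.F. Curtiss, R.C. Armstrong and O. Hassager,
{\it Dynamics of Polymeric Liquids}, Vol. 2, Wiley, New York (1987).

\bibitem{BCMPV05}
G. Boffetta, A. Celani, A. Mazzino, A. Puliafito and M. Vergassola,
J. Fluid Mech. {\bf 523}, 161 (2005).

\bibitem{B07}
A. Bistagnino, G. Boffetta, A. Celani, A. Mazzino, A. Puliafito and
M. Vergassola, J. Fluid Mech. {\bf 590}, 61 (2007); arXiv:nlin/0602005.

\bibitem{KP24}
R.R. Kerswell and J. Page, {\it Asymptotics of the centre mode instability in
viscoelastic channel flow: with and without inertia}, arXiv:2312.09340.

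\bibitem{VR76}
S.Ya. Vyshkind and M.I. Rabinovich, Sov. Phys. JETP {\bf 44}, 292 (1976).

\bibitem{WFO80}
J.-M. Wersinger, J.M. Finn and E. Ott, Phys. Fluids {\bf 23}, 1142 (1980).

\bibitem{CL04}
H.-K. Chen and C.-I. Lee, Chaos Solitons Fractals {\bf 21}, 957 (2004).

\bibitem{HP90}
D.W. Hughes and M.R.E. Proctor, Physica D {\bf 46}, 163 (1990).

\bibitem{HS10}
B. Helffer and J. Sj\"ostrand, {\it From resolvent bounds to semigroup bounds},
arXiv:1001.4171, Theorem 1.5 and Sec. 2.1.

\bibitem{D70}
R. Datko, J. Math. Anal. Appl. {\bf 32}, 610 (1970).

\bibitem{GS90}
C. Guillop\'e and J.-C. Saut, Nonlinear Anal. {\bf 15}, 849 (1990).

\bibitem{KMT08}
R. Kupferman, C. Mangoubi and E.S. Titi, Commun. Math. Sci. {\bf 6}, 235 (2008).

\bibitem{ZG04}
P. Zgliczy\'nski and M. Gidea, J. Differential Equations {\bf 202}, 32 (2004).

\end{thebibliography}
\end{document}
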